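\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\Nt{\hat{M}}
\def\qed{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pf}{\noindent{\em Proof.~}}

\begin{document}
\title{On entropy duality in arbitrary normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf 1. Introduction.}
Let $B\subset\R^n$ be an origin-symmetric convex body, with gauge $\|\cdot\|_B$
and polar $B^\circ$. For a bounded set $K$, the {\em covering number} $N(K,B)$
counts the translates of $B$ required to cover $K$. The {\em packing number}
$M(K,B)$ is the largest size of a subset of $K$ whose mutual distances are at
least $2$. In particular $N(K,2B)\le M(K,B)$. We write $\log$ for the binary
logarithm and $\ln$ for the natural one. The letters $C,c$ denote positive
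numerical constants, which may change from line to line.

In 1972 Pietsch \cite{Pie} asked, in the language of operators, whether
\begin{equation}\label{dc}
\log N(K,aB)\le b\log N(B^\circ,K^\circ)
\end{equation}
holds for all symmetric convex bodies with numerical constants $a,b$.
Artstein, Milman and Szarek \cite{AMS} proved this when one of the bodies is an
ellipsoid. With Tomczak-Jaegermann \cite{AMST}, and building on \cite{BPST},
they extended it to the case when one of the two norms is $K$-convex; the
constants then depend on the $K$-convexity constant $\kappa$. In 2026 the
conjecture was disproved by OpenAI \cite{OA}, with $B$ a cube.

This leaves the question of how large $a$ and $b$ have to be. The best general
estimates known to us involve the dimension. K\"onig and Milman \cite{KM} showed
that $\log N(K,B)\le\log N(B^\circ,K^\circ)+Cn$. E.~Milman \cite{Mi} obtained
(\ref{dc}) with $a=C\log n$ and $b=C\log n\log\log n$, and observed that $b=C$
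is possible with $a=C\sqrt n$.

We show that both $K$-convexity and the dimension can be dispensed with. Suppose
that $N(B^\circ,K^\circ)\le 2^k$. Our main result, Theorem \ref{main}, is that
for positive integers $a,b$,
\begin{equation}\label{binom}
\binom{a+b}{a}\ge k\quad\Longrightarrow\quad \log N(K,CaB)\le Cbk .
\end{equation}
Three special cases, in which $m$ is any positive integer, are
\begin{align}
\log N(K,C\log(2k)\,B)&\le Ck\log(2k),\label{s1}\\
\log N(K,Cm\,B)&\le Cm\,k^{1+1/m},\label{s2}\\
\log N(K,Cm\,k^{1/m}B)&\le Cm\,k.\label{s3}
\end{align}
By \cite{KM} only the range $k\le n$ is at issue, so (\ref{s1}) and (\ref{s3})
improve the two estimates of \cite{Mi}. Being free of the dimension, they apply
to every operator between Banach spaces. They show that the entropy numbers of an
operator and of its adjoint always have the same exponent of polynomial decay.

The method also sharpens the theorem of \cite{AMST} in its own setting. We prove
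(\ref{dc}) with $a=C\kappa^2$ and $b=C\kappa^2\log(2\kappa)$. The explicit
constants recorded in \cite{Mi} contain the factor $(10T_p)^{p/(p-1)}$, where
$T_p$ is a type $p$ constant. It is conjectured there that $a=b=C\kappa$ suffices.

In the other direction, we show that for every fixed $a$ the factor $b$ in
(\ref{dc}) must be at least a positive {\em power} of $k$. The ratio certified by
the estimates of \cite{OA} is at most $\log k$. Thus (\ref{s2}) has the right
form. We do not determine its exponent for convex bodies. We do find the order
of the exponent in the underlying comparison of packing with convexified packing.

Section 2 introduces the random affine functions on which the proof rests, and
section 3 establishes their properties. In section 4 we compare packing with
convexified packing, without any use of duality. Sections 5 and 6 deduce the
duality theorems, and section 7 contains the lower bounds.

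\bigskip\noindent{\bf 2. Convex separation and tests.}
Following \cite{AMST}, call $x_1,\dots,x_N$ {\em $B$-convexly separated} if each
$x_j$ lies at distance at least $1$ from the convex hull of the earlier points.
Equivalently, there are $y_j\in B^\circ$ with
\begin{equation}\label{cs}
\langle x_j-x_i,y_j\rangle\ge1\qquad(i<j).
\end{equation}
The greatest length of such a sequence in a set $T$ is denoted by $\Nt(T,B)$.

Until the end of section 4 we fix $B$, a number $R\ge1$ and a nonempty set
$T\subset RB$, which need not be convex. Put $\|\cdot\|=\|\cdot\|_B$ and
$$
\Nt=\Nt(T,B),\qquad \theta=(8R^2\Nt)^{-1},\qquad \ell=\log(1/\theta)\ge3 .
$$
Let $S\subset T$ be finite. For $s>0$, an {\em $s$-test} is a random affine
function $f$, with finitely many possible outcomes, whose linear part lies in
$B^\circ$ and which satisfies
$$
\E\, e^{sf(z)}\le1\qquad\hbox{for every }z\in S .
$$
When $s$ is large, a test is very unlikely to be large at any prescribed point.
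It may nevertheless always be large {\em somewhere}. We say that $P(s,\delta,n)$
holds if, for every $A\subset S$ with $|A|\ge n$, there is an $s$-test $f$ such
that $\max_A f\ge\delta$ for every outcome. (In this notation $n>0$ is a
cardinality threshold; the dimension will play no role.)

Tests can be combined by the usual argument for exponential supermartingales.
Suppose that $f_1,f_2,\dots,f_j$ are drawn in turn, and that each $f_i$ is an
$s_i$-test conditionally on the past. Successive conditioning shows that
\begin{equation}\label{comb}
s^{-1}\sum s_if_i\quad\hbox{is an $s$-test, where } s=\sum s_i .
\end{equation}
To make use of this, we need the $f_i$ to be large at a common point.

\bigskip\noindent{\bf 3. Constructing tests.}
The following lemma is the heart of the argument. At a bounded cost in height,
it turns a test that is large at one point into a test that is large on a fixed
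proportion of the set.

\begin{lem}\label{fat}
Assume $P(s,\delta,n)$, with $s\ge1/(2R^2)$. If $A\subset S$ and $|A|\ge2n$, then
there is an $s$-test each of whose outcomes is at least $\delta-2$ on at least
$\theta|A|$ points of $A$.
\end{lem}

\pf Let $L=\lceil|A|/2\rceil$. We draw pairs $(x_1,f_1),\dots,(x_L,f_L)$ in turn.
At step $i$ the set $A\setminus\{x_1,\dots,x_{i-1}\}$ has at least $n$ points.
Draw $f_i$ from a test for this set, and pick in the set a point $x_i$ with
$f_i(x_i)\ge\delta$. Let $(x,f)$ be one of the $L$ pairs, selected uniformly and
independently. Then $f$ is an $s$-test and $f(x)\ge\delta$. Since the $x_i$ are
distinct, $\Pr(x=z)\le2/|A|$ for each $z$.

Put $H(f)=\{z\in A: f(z)>\delta-1\}$. Call an outcome {\em bad} if
$|H(f)|<\theta|A|$, and let $p$ be the probability of a bad outcome. We claim that
$p<2\theta\Nt$.

Suppose not. If $(v_1,g_1),\dots,(v_j,g_j)$ are bad outcomes and $1\le j\le\Nt$,
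then
$$
\Pr\Big(x\in\bigcup_{i\le j}H(g_i)\Big)<2\theta j\le p .
$$
So there is a bad outcome $(v_{j+1},g_{j+1})$ with $v_{j+1}$ outside this union.
In this way we obtain $\Nt+1$ outcomes with
$g_i(v_j)\le\delta-1\le g_i(v_i)-1$ whenever $j>i$. Read backwards, the points
$v_j$ satisfy (\ref{cs}). This contradicts the definition of $\Nt$.

Hence $p<1/(4R^2)\le\min(1/4,s/2)$, and so $(1-p)^{-1}\le e^{2p}\le e^s$.
Conditioned on the outcome not being bad, $f-1$ is therefore an $s$-test. It has
the required property. \qed

We also need tests to start from. Let $t$ be a positive integer. One kind of test
exists in every space. A better kind exists if there is a positive integer $\tau$
such that
\begin{equation}\label{avg}
\E\Big\|\frac1\tau\sum_{i=1}^\tau(z_i-\E z_i)\Big\|\le t
\end{equation}
for all independent, identically distributed $z_i$ with finitely many values in
$T$. The second construction uses Maurey's sampling method \cite{Pi}, as do
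\cite{BPST} and \cite{AMST}.

\begin{lem}\label{start}
Suppose that the mutual distances in $S$ are at least $20t$.

\noindent{\rm(i)} The property $P(1/(2R^2),5t,2)$ holds.

\noindent{\rm(ii)} Under {\rm(\ref{avg})}, the property $P(s,5t,5e^{10t\tau s})$
holds for every $s>0$.
\end{lem}

\pf (i) Take distinct $x,x'\in A$ and $y\in B^\circ$ with
$\langle x-x',y\rangle\ge20t$. The function $g(z)=\langle z-(x+x')/2,y\rangle$ is
bounded in absolute value by $2R$ on $S$. Let $f=\pm g-1$, with a fair random
sign. Then $\max_Af\ge10t-1\ge5t$. For $s=1/(2R^2)$ we have
$\E e^{sf(z)}\le e^{-s+2s^2R^2}=1$.

(ii) Suppose that a nonempty $A\subset S$ has no test of the required kind.
Consider the vectors $(e^{sf(z)})_{z\in S}$, where $f$ is affine with linear part
in $B^\circ$ and $\max_Af\ge5t$. Their convex hull misses
$\{v\in\R^S: v\le 1\}$. By separation, there is a probability $q$ on $S$ with
$\E_qe^{sf}\ge1$ for all such $f$.

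Fix $x\in A$ and take $f(z)=\langle z-x,y\rangle+5t$. Let $D$ denote relative
entropy, with natural logarithms. The Gibbs variational formula gives, for each
$y\in B^\circ$,
$$
\max_p\big(\langle\E_pz-x,y\rangle-s^{-1}D(p\|q)\big)
=s^{-1}\ln\E_qe^{s\langle z-x,y\rangle}\ge-5t .
$$
By the minimax theorem, there is a probability $p$ on $S$ with
$$
\|\E_pz-x\|+s^{-1}D(p\|q)\le5t .
$$

Let $E_x\subset S^\tau$ consist of the tuples whose average is within $7t$ of $x$.
By (\ref{avg}) and Markov's inequality, $p^{\otimes\tau}(E_x)\ge1/2$. The data
processing inequality then yields
$$
5t\tau s\ge D(p^{\otimes\tau}\|q^{\otimes\tau})
\ge\tfrac12\ln\frac1{q^{\otimes\tau}(E_x)}-\ln2 .
$$
Thus $q^{\otimes\tau}(E_x)\ge\frac14e^{-10t\tau s}$. The sets $E_x$, $x\in A$, are
disjoint, so $|A|\le4e^{10t\tau s}$. \qed

\medskip\noindent{\bf 4. Packing and convexified packing.}
The comparison in \cite[Theorem 4]{AMST} requires $K$-convexity, and the one in
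\cite{BPST} (see \cite[\S2]{Mi}) depends on the distance to a $K$-convex space.
Part (a) below assumes nothing about the norm.

\begin{thm}\label{pack}
Let $T\subset RB$, with $R\ge1$, and let $\ell=\log(8R^2\Nt(T,B))$. Let $d,t$ be
positive integers such that either

\noindent{\rm(a)} $\binom{d+t}{t}\ge2R^2\ell$, or

\noindent{\rm(b)} $\binom{d+t}{t}\ge10t\tau$ for some $\tau$ satisfying
{\rm(\ref{avg})}.

\noindent Then
$$
\log M(T,10tB)\le(d+3)\ell+t .
$$
\end{thm}

\pf Let $S\subset T$ have mutual distances at least $20t$. If (a) holds, put
$s_0=1/(2R^2)$. Otherwise put $s_0=\ell/(10t\tau)$, which is then larger than
$1/(2R^2)$. In both cases $s_0\binom{d+t}{t}\ge\ell$, and Lemma \ref{start} gives
$P(s_0,5t,n_0)$ with $n_0=5e^\ell$. We claim that
\begin{equation}\label{ind}
P\Big(s_0\tbinom{j+i}{i},\ 5t-2i,\ 2^in_0\theta^{-j}\Big)
\qquad\hbox{holds for all } i,j\ge0 .
\end{equation}
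This is clear for $i=0$. Assume it for $i-1$ and all $j$, and let
$|A|\ge2^in_0\theta^{-j}$.

Put $A_j=A$, and proceed downwards through $m=j,j-1,\dots,0$. Given $A_m$ with
$|A_m|\ge2^in_0\theta^{-m}$, use Lemma \ref{fat} to draw an $s'_m$-test $f_m$,
where $s'_m=s_0\binom{m+i-1}{i-1}$, such that
$$
A_{m-1}:=\{z\in A_m: f_m(z)\ge5t-2i\}
$$
has at least $\theta|A_m|$ points. The last set $A_{-1}$ is nonempty, and all the
$f_m$ are at least $5t-2i$ on it. Since $\sum_{m=0}^js'_m=s_0\binom{j+i}{i}$, the
average (\ref{comb}) of the $f_m$ proves (\ref{ind}).

Now suppose that $|S|\ge2^{t+1}n_0\theta^{-d}$. Apply (\ref{ind}) with $i=t$ and
$j=d$, and then Lemma \ref{fat} once more. We obtain an $s$-test $f$, with
$s\ge\ell$, which is at least $3t-2\ge1$ on at least $\theta|S|$ points. Then
$$
1\ge\frac1{|S|}\sum_{z\in S}\E e^{sf(z)}\ge\theta e^s\ge2^{-\ell}e^\ell>1,
$$
which is absurd. Hence $\log|S|\le t+1+\log n_0+d\ell\le(d+3)\ell+t$, where we
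used $\ell\ge3$. \qed

\medskip\noindent{\bf 5. Duality of covering numbers in arbitrary spaces.}

\begin{thm}\label{main}
Let $K,B\subset\R^n$ be symmetric convex bodies, and let $a,b,k$ be positive
integers with $N(B^\circ,K^\circ)\le2^k$ and $\binom{a+b}{a}\ge k$. Then
$$
\log N(K,840\,aB)\le321\,bk .
$$
\end{thm}

The estimates (\ref{s1})--(\ref{s3}) follow from the inequalities
$\binom{2a}{a}\ge2^a$ and $\binom{m+b}{m}\ge(b/m)^m$. Exchanging the pairs $(K,B)$
and $(B^\circ,K^\circ)$ gives the reverse comparisons.

The proof needs two lemmas. The first is a variant of the pigeonhole argument in
\cite[Theorem 2]{AMST}.

\begin{lem}\label{pigeon}
If $T\subset K$ has diameter at most $\Delta$ in $\|\cdot\|_B$, then
$$\Nt(T,3B)\le(\Delta+3)\,N(B^\circ,K^\circ).$$
\end{lem}

\pf Let $x_j\in T$ and $y_j\in B^\circ$ satisfy
$\langle x_j-x_i,y_j\rangle\ge3$ for $i<j$. Consider those indices for which
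$y_j$ lies in a given translate $z+K^\circ$. For two such indices $i<j$ we have
$1\le\langle x_j-x_i,z\rangle\le\Delta+2$. So there are at most $\Delta+3$ of
them. \qed

The second lemma reduces the radius to a power of $k$. It uses the classical
choice of a maximal determinant, as in Auerbach's lemma and in the cross
approximation of matrices.

\begin{lem}\label{det}
If $k$ is a positive integer and $N(B^\circ,K^\circ)\le2^k$, then
$N(K,8k^2B)\le2^k$.
\end{lem}

\pf For $x_1,\dots,x_m\in K$ and $y_1,\dots,y_m\in B^\circ$, put
$A=(\langle x_i,y_j\rangle)$ and $Q=[-1,1]^m$. The map
$y\mapsto(\langle x_i,y\rangle)_i$ sends $K^\circ$ into $Q$. The image of
$B^\circ$ contains a cross-polytope of volume $2^m|\det A|/m!$. Hence
\begin{equation}\label{vol}
|\det A|\le2^km! .
\end{equation}

Let $r=2k^2$. Choose $0\le m\le k$ and the vectors so as to maximize
$r^{-m}|\det A|$, with $m$ as small as possible; the empty determinant is $1$.
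By (\ref{vol}), $m<k$. If $m=0$, then $K\subset rB$ and we are done. So assume
$m\ge1$.

Write $\pi x=(\langle x,y_j\rangle)_j$. Cramer's rule and maximality give three
facts:
\begin{itemize}
\item $\pi K\subset A^{\top}Q$;
\item for $y\in B^\circ$ we have $(\langle x_i,y\rangle)_i=A\gamma$ with
$\gamma\in Q$;
\item the entries of $A^{-1}$ are at most $1/r$ in absolute value, so that
$(r/m)Q\subset A^{\top}Q$.
\end{itemize}
Bordering $A$ by $x\in K$ and $y\in B^\circ$ multiplies the determinant by
$\langle x,y\rangle-\langle\pi x,\gamma\rangle$. By maximality, this factor is at
most $r$ in absolute value. Consequently
$$
\|x-x'\|_B\le2r+m\|\pi x-\pi x'\|_\infty\qquad(x,x'\in K).
$$

Take a subset of $K$ with mutual distances greater than $4r$. The corresponding
cubes $\pi x+(r/m)Q$ are disjoint and lie in $2A^{\top}Q$. Their number is at most
$(2m/r)^m|\det A|\le2^km!\,(m/k^2)^m\le2^k$. A maximal such subset gives the
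required covering. \qed

\noindent{\em Proof of Theorem \ref{main}.~}
We may assume that $a\le k$, because $\binom{k+b}{k}\ge k$. By Lemma \ref{det},
$K$ is a union of at most $2^k$ pieces, each contained in a translate of $8k^2B$.
Let $T$ be one of them, moved to the origin. Lemma \ref{pigeon} gives
$\Nt(T,3B)\le19k^22^k$.

Apply Theorem \ref{pack} with the ball $3B$ and with $R=3k^2$, $t=14a$, $d=14b$.
Then $\ell\le18k$, and
$$
\binom{d+t}{t}\ge\binom{a+b}{a}^{14}\ge2^9k^5\ge2R^2\ell .
$$
Therefore
$$
\log N(T,840aB)\le\log M(T,420aB)\le(14b+3)18k+14a\le320bk .
$$
Adding $k$ for the number of pieces finishes the proof. \qed

For an operator $u:E\to F$, recall that the entropy number $e_k(u)$ is the infimum
of those $\varepsilon$ for which $2^{k-1}$ balls of radius $\varepsilon$ cover
$u(B_E)$.

\begin{cor}\label{op}
Let $u$ be a bounded operator between Banach spaces, and let
$\binom{a+b}{a}\ge k$. Then
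$$
e_{Cbk}(u^*)\le Ca\,e_k(u)\qquad\hbox{and}\qquad e_{Cbk}(u)\le Ca\,e_k(u^*).
$$
In particular, if one of the sequences $e_k(u)$, $e_k(u^*)$ is $O(k^{-\alpha})$
for some $\alpha>0$, then the other is $O(k^{-\alpha}\log^{1+\alpha}k)$.
\end{cor}

\pf Let $\varepsilon>e_k(u)$ and $\rho=3360a\varepsilon$. Suppose that finitely
many $g_i\in B_{F^*}$ satisfy $\|u^*(g_i-g_j)\|>\rho$, and choose
$x_{ij}\in B_E$ witnessing these inequalities. Let $K$ and $L$ be the symmetric
convex hulls of the $g_i$ and of the $x_{ij}$. Pair their spans by
${\rm Re}\,g(ux)$ and factor out the null spaces. Then $K$ and $L$ become convex
bodies in dual finite-dimensional spaces, and $N(L,2\varepsilon K^\circ)\le2^k$.

Theorem \ref{main}, with $B=2\varepsilon L^\circ$, shows that there are at most
$2^{321bk}$ of the $g_i$. A maximal such family is a $\rho$-net, which proves the
first inequality. For the second, exchange the roles of vectors and functionals.
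The last assertion follows on taking $a=b=\lceil\log2k\rceil$. \qed

\medskip\noindent{\bf 6. The constants in $K$-convex spaces.}
The $K$-convexity constant of a space $X$ is the supremum over $t$ of the norm of
the Rademacher projection on $L_2(\{-1,1\}^t;X)$. It is the same for $X$ and for
$X^*$. Hence the next theorem also yields the reverse inequality.

\begin{thm}\label{Kconvex}
Let $K,B\subset\R^n$ be symmetric convex bodies. If one of the norms
$\|\cdot\|_K$, $\|\cdot\|_B$ has $K$-convexity constant at most $\kappa$, then
$$
\log N(K,C\kappa^2B)\le C\kappa^2\log(2\kappa)\,\log N(B^\circ,K^\circ).
$$
\end{thm}

We use the Reduction Lemma \cite[Proposition 12]{AMS}, in the form stated in
\cite[Theorem 2.1]{Mi}. {\em Fix one of the bodies $K,B$, and let
$\alpha,\beta\ge1$. Suppose that
$$
\log N(K,B)\le\beta\log N(B^\circ,\alpha^{-1}K^\circ)
$$
for every choice of the other body with $K\subset4B$. Then, for every choice of
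the other body,}
$$
\log N(K,B)\le\beta\log(48\alpha)\log N(B^\circ,(8\alpha)^{-1}K^\circ).
$$

\noindent{\em Proof of Theorem \ref{Kconvex}.~}
We first adapt the standard lower estimate for the $K$-convexity constant of
$\ell_1^N$. Let $x_\omega$, $\omega\in\{-1,1\}^t$, lie in the unit ball of the
$K$-convex norm, and let $\epsilon_\omega$ be independent random signs. The
Rademacher projection of $\omega\mapsto\epsilon_\omega x_\omega$ is
$$
\omega\mapsto2^{-t}\sum_{\omega'}\langle\omega,\omega'\rangle\,
\epsilon_{\omega'}x_{\omega'},
$$
and its mean norm is at most $\kappa$. After averaging over the signs we may
replace $\langle\omega,\omega'\rangle$ by its absolute value. The mean of this
absolute value over $\omega$ does not depend on $\omega'$, and it is at least
$\sqrt{t/3}$ by Khintchine's inequality. Jensen's inequality now gives
\begin{equation}\label{rad}
\E\Big\|2^{-t}\sum_\omega\epsilon_\omega x_\omega\Big\|\le\kappa\sqrt{3/t}.
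\end{equation}

Assume $K\subset4B$. Put $t=\lceil10^5\kappa^2\rceil$, $\tau=2^t$ and
$B'=B/(20t)$. Whichever of the two norms is $K$-convex, symmetrization and
(\ref{rad}) show that independent, identically distributed $z_i\in K$ satisfy
$$
\E\Big\|\frac1\tau\sum(z_i-\E z_i)\Big\|_B\le8\kappa\sqrt{3/t}\le\frac1{20}.
$$
This is (\ref{avg}) for the ball $B'$. Also $\binom{2t}{t}\ge10t\tau$. So Theorem
\ref{pack}(b), with $d=t$ and $R=80t$, gives
$$
\log N(K,B)\le\log M(K,10tB')\le(t+3)\ell+t .
$$

Let $N=N(B^\circ,K^\circ/(60t))$. Lemma \ref{pigeon}, applied with the ball
$B'/3$, gives $\Nt(K,B')\le483\,tN$. We may assume that $K\not\subset B$. Then
$B^\circ$ contains a segment of $K^\circ$-length greater than $2$, so $N\ge60t$.
Hence $\ell\le C\log N$, and so $\log N(K,B)\le Ct\log N$. Now apply the Reduction
Lemma with $\alpha=60t$ and $\beta=Ct$, and rescale. \qed

\medskip\noindent{\bf 7. Lower bounds.}

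\begin{thm}\label{lower}
Let $a,b\ge2$ be integers. In each statement below, $B$ is the cube $[-1,1]^n$ in
a suitable dimension.

\noindent{\rm(i)} There are an integer $k$ with $b\le k\le b^{Ca}$ and a set
$T\subset2aB$ such that
$$\Nt(T,B)\le2^k\qquad\hbox{and}\qquad\log M(T,aB)\ge bk.$$

\noindent{\rm(ii)} There are an integer $k$ with $b\le k\le b^{\exp(Ca)}$ and a
symmetric convex body $K$ such that
$$N(B^\circ,K^\circ)\le2^k\qquad\hbox{and}\qquad\log N(K,aB)\ge bk.$$
\end{thm}

Both examples rest on the construction of \cite{OA}. From there we take the
finite-field partitions, the logarithmic profile, and the idea of replacing
centres by labels of pivots. The same paper already shows that $M$ and $\Nt$ are
not equivalent. What is added here is the linear profile in (i), and a sampling
step in (ii) which removes an exponential term from the count. We include all the
details.

Let $h,r\ge2$. Let $P_j$ be the space of homogeneous polynomials of degree $j$ in
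$r$ variables over the field with $q=2^\nu$ elements. Put
$$
G=P_h^*,\qquad D=\dim P_h=\tbinom{r+h-1}{h},\qquad D'=\dim P_{h-1},\qquad
w=4h^2D .
$$
Note that $r\le D'\le hD/r$. Given $\lambda_1,\dots,\lambda_w\in P_1$, let
$W_i\subset G$ be the annihilator of $\lambda_iP_{h-1}$. It has at most $q^{D'}$
cosets. Put $W_J=\sum_{i\in J}W_i$. For $I\subset\{1,\dots,w\}$ define
$$
\rho_I(x)=\min\{|J|: J\subset I,\ x\in W_J\},
$$
with $\min\emptyset=\infty$. The function $\rho_I$ is symmetric and subadditive.
Call $I$ {\em large} if it omits at most $2hD=w/(2h)$ indices.

\begin{lem}[after \cite{OA}]\label{sep}
If $q>h^2w^{2h}$, the $\lambda_i$ can be chosen so that for each nonzero $x\in G$
there is a large $I$ with $\rho_I(x)>h$.
\end{lem}

\pf Choose the $\lambda_i$ independently and uniformly. For $x\ne0$, call an
$h$-element set $J$ {\em null} if $x(\prod_{i\in J}\lambda_i)=0$. This expression
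is a nonzero multilinear form in the $\lambda_i$, so it vanishes with probability
at most $h/q$. Disjoint sets give independent events. The probability that some
$x\ne0$ has $2D$ disjoint null sets is therefore at most
$q^D(w^hh/q)^{2D}<1$.

Fix a choice for which this does not happen. Given $x$, delete a maximal disjoint
family of null sets. What remains is a large set $I$ containing no null set. If
$x\in W_J$ with $J\subset I$ and $|J|\le h$, then any $h$-element set between $J$
and $I$ would be null. Hence $\rho_I(x)>h$. \qed

\noindent{\em Proof of Theorem \ref{lower}.~}
Index the coordinates of $\R^n$ by the pairs $\alpha=(I,v)$, with $I$ large and
$v\in G$. By averaging over $i$, we have the following fact.
\begin{quote}
$(*)$ For any nonnegative weights on the pairs, of total mass at most $1$, there
is an index $i$ such that the pairs with $i\notin I$ have mass at most $1/(2h)$.
\end{quote}

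(i) Take $h=4a-1$ and $r=2hb$, and let $\nu$ be the least integer allowed by Lemma
\ref{sep}. Let $T$ consist of the vectors
$$
\tilde x=\big(\tfrac12\min\{\rho_I(x-v),h+1\}\big)_{(I,v)},\qquad x\in G .
$$
They lie in $2aB$, and by Lemma \ref{sep} their mutual distances equal $2a$. So
$\log M(T,aB)=D\nu$.

For $y\in B^\circ$, apply $(*)$ to the weights $|y_\alpha|$, obtaining an index
$i(y)$. If $x-x'\in W_{i(y)}$, then
$$
|\langle\tilde x-\tilde x',y\rangle|\le\frac12+\frac{h+1}{4h}<1 .
$$
In a sequence $(\tilde x_j)$ satisfying (\ref{cs}), the pairs
$(i(y_j),\,x_j+W_{i(y_j)})$ are therefore distinct. Hence
$\Nt(T,B)\le wq^{D'}\le2^k$, where $k=2D'\nu$. Finally $D\nu\ge bk$, while
$D\le(9b)^h$ and $\nu\le Ch\log w$ give $k\le b^{Ca}$.

(ii) Take $m=96a$, $h=2^m-1$, $r=4mhb$ and $\nu=w^5$. Put
$$
\phi(\rho)=\big(1-m^{-1}\log(1+\rho)\big)_+,\qquad
g_\alpha(x)=\phi(\rho_I(x-v)).
$$
The function $\phi$ is nonincreasing, vanishes on $[h,\infty]$, and satisfies
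$\phi(\rho)-\phi(2\rho+1)\le1/m$. By Lemma \ref{sep}, the vectors
$\tilde x=(g_\alpha(x))_\alpha$ have mutual distances $1$.

We claim that there is a list of at most $2^{2mD'\nu}$ functions on $G$ which
approximates, uniformly within $4/m$, every $F=\sum\mu_\alpha g_\alpha$ with
$\mu_\alpha\ge0$ and $\sum\mu_\alpha\le1$. Fix in advance a representative of each
coset of each $W_i$. We modify $F$ in four steps, each with error at most $1/m$.

{\em Step 1.} Choose $i$ by $(*)$, and discard the terms with $i\notin I$.

{\em Step 2.} For a list of pivots $z_j\in G$, put
$\sigma_\alpha=\min_j\rho_I(v-z_j)$. Start with the pivot $0$. Keep adding pivots
as long as one can be found which increases $\sum\mu_\alpha\phi(\sigma_\alpha)$ by
more than $1/m$. This stops with at most $m$ pivots; by repeating one we may
assume that there are exactly $m$. At that stage
$$
\sum\mu_\alpha\big(g_\alpha(x)-\phi(\sigma_\alpha)\big)_+\le1/m
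\qquad\hbox{for all }x\in G .
$$
So we may replace $g_\alpha(x)$ by $\phi(\max\{\rho_I(x-v),\sigma_\alpha\})$.

{\em Step 3.} Let $z_j'$ be the representative of $z_j+W_i$. If the pivot $z_j$
attains $\sigma_\alpha$, then $\rho_I(v-z'_j)\le\sigma_\alpha+1$. So each of the
numbers
$$
\max\{\rho_I(x-v),\sigma_\alpha\},\qquad\max\{\rho_I(x-z_j'),\sigma_\alpha\}
$$
is at most twice the other plus one. We replace the first by the second. The
result is a convex combination of the functions
$$
\psi_{j,I,\sigma}(x)=\phi(\max\{\rho_I(x-z_j'),\sigma\}),\qquad
1\le j\le m,\quad 0\le\sigma\le h .
$$
These include the zero function, and there are at most $2^{2w}$ of them.

{\em Step 4.} For $\xi\in G$ put ${\cal J}(\xi)=\{J:|J|\le h,\ \xi\in W_J\}$. This
family is determined by the subspace $\bigcap_{J\in{\cal J}(\xi)}W_J$, which is
already an intersection of at most $D$ of the $W_J$. Hence there are at most
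$(w+2)^{hD}\le2^{w^2}$ such families, however large $q$ is. The values of all the
$\psi_{j,I,\sigma}$ at $x$ depend only on the $m$ families ${\cal J}(x-z_j')$. So
at most $2^{mw^2}$ points $x$ need to be considered.

Sample $m^3w^2$ of the functions independently, according to their weights. By
Hoeffding's inequality, the probability that their average is in error by more
than $1/m$ at some $x$ is at most $2\cdot2^{mw^2}e^{-2mw^2}<1$. Fix a successful
sample.

The final function is specified by $i$, by $m$ cosets of $W_i$, and by the sample.
The logarithm of the number of possibilities is at most
$$
\log w+mD'\nu+2m^3w^3\le2mD'\nu .
$$
This proves the claim.

Put $k=4mD'\nu$, and split each $y\in B^\circ$ into its positive and negative
parts. By the claim, $B^\circ$ is a union of at most $2^k$ classes, in each of
which $\max_x|\langle\tilde x,y-y'\rangle|\le16/m$. Let
$$
K=3a\,{\rm conv}\{\pm\tilde x:x\in G\}+\tfrac14B .
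$$
For $y,y'$ in the same class, $\|y-y'\|_{K^\circ}\le48a/m+1/2=1$. Thus
$N(B^\circ,K^\circ)\le2^k$. A translate of $aB$ contains at most one of the points
$3a\tilde x$, so $\log N(K,aB)\ge D\nu\ge bk$. Finally $k\le w^6$ and
$D\le(14mb)^h$, whence $k\le b^{\exp(Ca)}$. \qed

\medskip\noindent{\bf 8. Final remarks.}
For a fixed large integer $a$, let $\vartheta(a)$ be the infimum of the exponents
$\vartheta$ such that $N(B^\circ,K^\circ)\le2^k$ implies
$\log N(K,aB)\le C_{a,\vartheta}\,k^{1+\vartheta}$ for all symmetric convex
bodies. Define $\hat\vartheta(a)$ in the same way for sets $T\subset2aB$, with the
hypothesis $\Nt(T,B)\le2^k$ and with $M(T,aB)$ in the conclusion. Theorems
\ref{pack}, \ref{main} and \ref{lower} give
$$
\frac ca\le\hat\vartheta(a)\le\frac Ca,\qquad\qquad
e^{-Ca}\le\vartheta(a)\le\frac Ca .
$$
So the comparison of packing with convexified packing is of the optimal order for
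general sets.

For convex bodies our bounds do not match, and we have not been able to close the
gap. Taking $b=2^{2^a}$ in Theorem \ref{lower}(ii) shows that the dilation factor
$\log(2k)$ in (\ref{s1}) cannot be replaced by $o(\log\log k)$, even if any fixed
power of $\log k$ is allowed on the right. The optimal dilation thus lies between
$\log\log k$ and $\log k$. By Theorem \ref{lower}(i), a smaller order for
$\vartheta(a)$ cannot come from improving Theorem \ref{pack} for arbitrary sets.

Two further questions remain open here. Theorem \ref{Kconvex} gives constants that
are polynomial in $\kappa$, but it falls short of the linear dependence
conjectured in \cite{Mi}. We also do not know whether the logarithmic factor can
be removed from the last assertion of Corollary \ref{op}.

\end{document}
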